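# Symplectic Haefliger structures in the optimal range, and a Mather–Thurston theorem for symplectomorphisms

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Manifolds are smooth and have no boundary, homology is integral, and $n\ge1$. Let $\Gamma$ be the groupoid of germs of symplectomorphisms of $\mathbb R^{2n}$.

Let $E\to N$ be a symplectic vector bundle of rank $2n$ with zero section $z$. A *$\Gamma$-structure on $E$* is a germ along $z(N)$ of a closed 2-form $\Omega$ which satisfies $\Omega^{n+1}=0$ and induces the given symplectic form on each $E_b=T_{z(b)}E_b$. Its formal data are $E$ and $[z^*\Omega]\in H^2(N;\mathbb R)$. Let $F$ be the homotopy fibre of the corresponding map
$$B\Gamma\to BSp(2n,\mathbb R)\times K(\mathbb R,2).$$

### Previous results

- Haefliger [H] proved that $F$ is $(2n-1)$-connected, and McDuff [M2] that it is $2n$-connected.
- Laudenbach and Meigniez proved that the forgetful map from tangential $\Gamma$-structures to formal symplectic structures is a homotopy equivalence when $\dim N=2n$ [LM, Theorem 1.5]. Their strongest form of this result realizes any family of formal data, relative to the boundary of the parameter disc, when $\dim N\le 2n+1$ [LM, Theorem 4.1].
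- For other geometries, the next homotopy group was computed from a Mather–Thurston theorem. Such theorems are known for diffeomorphisms [T, Ma], volume-preserving diffeomorphisms [M1], and contactomorphisms and PL homeomorphisms [N].

I know of no Mather–Thurston theorem for symplectomorphisms, and no computation of $\pi_{2n+1}F$, when $n\geq2$.

### New results

**Theorem A.** *Let $\dim N\le 2n+2$ and let $E\to N$ have rank $2n$. Let $\omega_u$ be fibrewise symplectic forms on $E$ and $\sigma_u$ closed 2-forms on $N$, depending smoothly on $u\in D^k$, $k\ge0$. For $u$ near $\partial D^k$, let $\Omega_u$ be a smooth family of $\Gamma$-structures on $(E,\omega_u)$ with $z^*\Omega_u=\sigma_u$. The following are equivalent.*

1. *The family $(\Omega_u)_{u\in\partial D^k}$ extends to a smooth family of $\Gamma$-structures on $(E,\omega_u)$, $u\in D^k$, with $[z^*\Omega_u]=[\sigma_u]$.*
2. *$[\sigma_u]^{n+1}=0$ for all $u$.*

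*The dimension bound is optimal: for every $n$, the statement fails for $N=S^2\times S^{2n+1}$ and $k=1$.*

Condition 2 is vacuous in the range of [LM]. It also holds for $\sigma_u=\chi(u)z^*\Omega_u$, where $\chi$ is a cut-off function equal to 1 near $\partial D^k$. Hence **the forgetful map from $\Gamma$-structures to fibrewise symplectic forms is a weak equivalence for every bundle of rank $2n$ over every manifold of dimension at most $2n+2$.** Here homotopy groups are computed with smooth families.

An element of $\pi_{2n+1}F$ is represented by a $\Gamma$-structure on the trivial bundle over $S^{2n+1}$ with $z^*\Omega=d\theta$. Put
$$\operatorname{cs}=\int_{S^{2n+1}}\theta\wedge(d\theta)^n .$$
This classical invariant is onto $\mathbb R$. We show that it is the only invariant.

**Theorem B.** *The map $\operatorname{cs}:\pi_{2n+1}F\to\mathbb R$ is an isomorphism.*

Let $(M,\omega)$ be a symplectic $2n$-manifold. We use the following standard simplicial models.

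- The $q$-simplices of $\overline B\mathrm{Symp}_c(M)$ are the foliated products $\Delta^q\times M$ with compactly supported symplectic holonomy.
- The $q$-simplices of $\mathcal L(M)$ are the $\Gamma$-structures on the bundle $TM$ over $\Delta^q\times M$ which equal $\exp^*\omega$ outside a compact set. This models the space of compactly supported lifts to $B\Gamma$ of the classifying map of $TM$.

**Theorem C.** *For every symplectic manifold $M$, the natural map from $\overline B\mathrm{Symp}_c(M)$ to the base component of $\mathcal L(M)$ is a homology isomorphism.*

For $n=1$, Theorems B and C belong to McDuff's volume-preserving theory [M1], combined with Banyaga's theorem [B]. They are new for $n\ge2$.

**Corollary D.** *Let $N$ be an open manifold of dimension at most $2n+3$ and let $a\in H^2(N;\mathbb R)$. A 2-form of constant rank $2n$ on $N$ is homotopic, through such forms, to a closed one in the class $a$ if and only if $a^{n+1}=0$.*

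The other geometries considered in [LM] are not treated here.

### Method

Thurston's fragmentation homotopy [Ma, N] destroys the symplectic form on the fibres. We restore it by a canonical Moser isotopy which respects faces and supports. We then deloop one coordinate at a time, in the spirit of Mather, Thurston and Segal. The comparison is arranged so that it never requires compressing a large set into a small one. Finally, we run the torus argument of Thurston and Banyaga with parameters.

## 2. Flat Hamiltonian connections

### 2.1. Sheaves

To a sheaf of sets $\mathcal S$ on smooth manifolds, associate the simplicial set $S$ whose $q$-simplices are germs of sections along $\Delta^q$ in its affine span. We use two results of Madsen and Weiss [MW, §2.4 and Appendix A].

- **(S1)** Concordance classes in $\mathcal S(B)$ correspond, by means of smooth triangulations, to homotopy classes of maps $B\to|S|$.
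- **(S2)** Suppose that, for a map of sheaves, every concordance lifts once its initial value is lifted. Then its fibres represent its homotopy fibres.

In [MW], simplices are sections over the whole affine span. This gives the same homotopy type. Indeed, let $\chi$ be smooth, zero on $(-\infty,0]$ and positive elsewhere. The maps $t\mapsto(\chi(t_i)/\sum_j\chi(t_j))_i$ send the span into $\Delta^q$, commute with faces, and are linearly homotopic to the identity.

A section over a convex polytope defines a map to $S$ from the contractible complex of affine simplices of that polytope. Thus affine subdivision does not change homotopy classes, and face-compatible sections over prisms define homotopies.

### 2.2. Connections

Let $P$ be the interior of $D^k$, a point if $k=0$. In §§2–5, all forms depend smoothly on $u\in P$. The operator $d$ never differentiates $u$, so we may pull back by maps that depend on $u$.

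Let $(M,\omega)$ be a symplectic $2n$-manifold. A *connection with base $B$* is a 1-form $A$ on an open subset of $B\times M$ that vanishes on vertical vectors, that is, on vectors tangent to $M$. It is *flat* if $(\omega+dA)^{n+1}=0$.

For $A=\sum H_i\,dt_i$, flatness means $\partial_iH_j-\partial_jH_i=\{H_i,H_j\}$, with the appropriate sign convention. Flat connections pull back under maps of the base. A connection with one-dimensional base is flat, and a connection whose base is a point is zero.

Let $\beta$ be any 1-form on an open subset of $B\times M$ with $(\omega+d\beta)^{n+1}=0$. Where $\omega+s\,d\beta$ is nondegenerate on the fibres, define a vertical vector field $W_s$ by requiring that
$$\alpha_s=\beta+\iota_{W_s}(\omega+s\,d\beta)$$
vanish on vertical vectors. Where the flow $\psi_s$ of $W_s$ exists for $0\le s\le1$, put
$$\beta^\sharp=\int_0^1\psi_s^*\alpha_s\,ds .$$

**Lemma 1.** *The form $\beta^\sharp$ is a flat connection, and $\omega+d\beta^\sharp=\psi_1^*(\omega+d\beta)$. The construction commutes with maps of the base. On an open set where $\beta$ is already a connection, $\beta^\sharp=\beta$.*

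*Proof.* Cartan's formula gives $\frac d{ds}\psi_s^*(\omega+s\,d\beta)=d\psi_s^*\alpha_s$. This proves the identity and flatness. Since $\psi_s$ preserves each fibre, $\beta^\sharp$ vanishes on vertical vectors. On each fibre, $W_s$ depends only on the restriction of $\beta$ to that fibre, and vanishes where that restriction vanishes. This gives the other assertions. ∎

### 2.3. Two functors

Let $Z\subset M$ be locally closed. Define two sheaves.

- $\mathcal X_Z(B)$ consists of germs along $B\times Z\times P$ of flat connections with base $B$.
- $\mathcal Y_Z(B)$ consists of germs of flat connections with base $B\times M$, taken along $\{(b,y,x,u):y=x\in Z\}$. Here $(b,y)$ is the base point and $x$ is the fibre coordinate.

In both cases the *support* is the closed subset of $B\times Z\times P$ where the germ is nonzero. We require it to be proper over $B$.

Write $X(Z)$ and $Y(Z)$ for the associated simplicial sets, based at $0$. Their simplices have compact support, and $X(Z)$ has a single vertex. Pulling back by the projection $B\times M\to B$ gives a support-preserving injection
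$$j:X(Z)\to Y(Z).$$

Let $T$ be $X$ or $Y$. For $C$ closed in $Z$, there is a restriction $T(Z)\to T(C)$. For $U$ open in $Z$, extension by zero identifies $T(U)$ with the simplices supported over $U$. For open subsets we have
$$T(U\cap U')=T(U)\cap T(U'),\qquad T(U\sqcup U')=T(U)\times T(U').$$

Put $F_P=X(\{0\})$, where $0\in\mathbb R^{2n}$. The base homotopy $(b,y)\mapsto(b,sy)$ shows that **$j$ is a homotopy equivalence when $Z$ is a point**.

**Lemma 2.** *For $C$ closed in $Z$, the sequence $Y(Z\setminus C)\to Y(Z)\to Y(C)$ is a homotopy fibre sequence.*

*Proof.* We check the hypothesis of (S2). Let $A\in\mathcal Y_Z(B)$, and let $G$ be a concordance starting at $A|_C$. Represent $G$ over a neighbourhood of $B\times C\times P$, with initial value $A$ and vanishing outside a set proper over $B$.

Choose a cut-off $\chi(b,y,u)$ supported in this neighbourhood and equal to 1 near $B\times C\times P$. Pull $G$ back by the base map $(s,b,y)\mapsto(\chi s,b,y)$, and use $A$ outside the support of $\chi$. This lifts $G$. To make the lift stationary at its ends, reparametrize $s$ in the regions where $G$ is stationary. ∎

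### 2.4. Relation to $\Gamma$-structures

Given a closed 2-form $\sigma$ on the base, a *marked structure* is a pair $(\Omega,\theta)$, where $\Omega$ is a $\Gamma$-structure and $z^*\Omega=\sigma+d\theta$. Consider two cases.

- **(a)** The base is $B$, the bundle is $B\times\mathbb R^{2n}$, and $\sigma=0$.
- **(b)** The base is $B\times M$, the bundle is $TM$, and $\sigma=\omega$. We identify a neighbourhood of the zero section with a neighbourhood of the diagonal by $(y,v)\mapsto(y,\exp_yv)$.

In both cases a germ $A$ of flat connection gives the marked structure $(\omega+dA,z^*A)$.

**Lemma 3.** *In cases (a) and (b), every marked structure is naturally concordant to one given by a connection. The concordance keeps $\theta$ fixed, and is stationary wherever the structure is already given by a connection.*

*Proof.* Let $p$ be the bundle projection and $I$ the fibrewise radial homotopy operator. Put $\beta=p^*\theta+I(\Omega-\omega)$. Then $\Omega=\omega+d\beta$, and the restriction of $\beta$ to each fibre vanishes to second order at the origin.

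Thus $\psi_s$ exists near the zero section, fixes it, and induces the identity on its normal bundle. Pulling $\Omega$ back by $(s,e)\mapsto\psi_s(e)$ gives a concordance to $\omega+d\beta^\sharp$, and $z^*\beta^\sharp=\theta$. If the structure comes from a connection $A$, then $IA=0$, so $\beta=A$. ∎

Structures on the trivial bundle represent the homotopy fibre of $B\Gamma\to BSp(2n,\mathbb R)$ [H]. Closed 2-forms on simplices form a $K(\mathbb R,2)$, and $d$ is a Kan fibration onto it from the contractible simplicial group of 1-forms. Hence marked structures of type (a) represent $F$. By Lemma 3, **$F_P\simeq F$ when $P$ is a point**.

## 3. Cutting

A *system of cuts* in $Z$ is an infinite family $(C_s)_{s\in S}$ of pairwise disjoint closed subsets. Put $U_s=Z\setminus C_s$.

**Proposition 4.** *The inclusion $\bigcup_sX(U_s)\subset X(Z)$ is a weak equivalence. The same holds for $Y$ if every $Y(C_s)$ is connected.*

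*Proof for $X$.* Call the projection to $Z\times P$ of the support of a simplex its *shadow*. Take a finite collection of simplices, closed under faces and of dimension less than some $m$. We deform it into $\bigcup_sX(U_s)$ without enlarging the shadow of any simplex. This proves that all relative homotopy groups vanish.

Shrink $M$ so that $Z$ is closed. Choose $m$ of the cuts, $C_1,\dots,C_m$, and a smooth partition of unity $\rho_1,\dots,\rho_m$ on $M$ with $\rho_i=1$ near $C_i$. Choose smooth nondecreasing functions $\phi_i:\mathbb R\to[0,1]$, rising from 0 to 1, with $\phi_i'$ supported in $((i-1)/m,i/m)$.

Write $\Delta^q=\{0\le t_1\le\dots\le t_q\le1\}$. Define $\tau:[0,1]\times\Delta^q\times M\to\Delta^q$ by
$$\tau_l(r,t,x)=(1-r)t_l+r\sum_i\rho_i(x)\phi_i(t_l).$$
These maps commute with the face inclusions.

Let $K\subset Z\times P$ be the union of the shadows. Choose compact neighbourhoods $K_1\subset\operatorname{int}K_2$ of $K$ in $M\times P$, small enough that all our simplices have face-compatible representatives near $\Delta^q\times K_2$.

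Subdivide barycentrically many times, and pull each small simplex back to the standard one. The resulting connections $A$ are arbitrarily $C^1$-small on $\Delta^q\times K_2$. For each of them put
$$\beta=\Phi^*A,\qquad\Phi(r,t,x)=(\tau(r,t,x),x).$$
Since $\Phi$ preserves $x$, we have $\omega+d\beta=\Phi^*(\omega+dA)$, whose $(n+1)$st power is zero.

The map $\tau$ was fixed before subdividing, so $\beta$ and $d\beta$ are uniformly small. Therefore $W_s$ is defined and small, and its trajectories from $K_1$ remain in $\operatorname{int}K_2$. Lemma 1 gives flat connections $\beta^\sharp$ over $\operatorname{int}K_1$ with base $[0,1]\times\Delta^q$. They are compatible with faces and restrict to $A$ at $r=0$.

Near a point of $Z\times P$ outside the shadow of $A$, we have $\beta=0$, hence $\beta^\sharp=0$. So the germ of $\beta^\sharp$ extends by zero along $Z\times P$. This gives a homotopy that does not enlarge shadows.

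Finally, restrict to $r=1$ and subdivide $\Delta^q$ by the hyperplanes $t_l=i/m$. Since $q<m$, for each cell there is an $i$ such that no coordinate on the cell lies in $((i-1)/m,i/m)$. Near the product of this cell with $C_i$, the map $\tau(1,\cdot,\cdot)$ is constant. There $\beta=0$, and so $\beta^\sharp=0$. The cell therefore maps into $X(Z\setminus C_i)$.

*Proof for $Y$.* Let $E_s\to|Y(Z)|$ be the pull-back of the based path fibration of $|Y(C_s)|$. Its fibres are nonempty, because $Y(C_s)$ is connected. For finite nonempty $I\subset S$, Lemma 2 identifies $Y(\bigcap_{s\in I}U_s)$, naturally in $I$ and up to weak equivalence, with the fibre product of the $E_s$, $s\in I$.

A union of $m$ of the subcomplexes $Y(U_s)$ is the homotopy colimit of their intersections. It is therefore equivalent, over $|Y(Z)|$, to the fibrewise join of $m$ of the $E_s$. A join of $m$ nonempty spaces is $(m-2)$-connected. Pass to the colimit over finite subsets of $S$. ∎

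Let $(T,T')$ be either $(Y,X)$ or $(X,*)$, and write $h_q(Z)=H_q(T(Z),T'(Z))$. Order $S$. Whenever Proposition 4 applies, there is a Mayer–Vietoris spectral sequence
$$E^1_{p,q}=\bigoplus_{s_0<\dots<s_p}h_q(U_{s_0}\cap\dots\cap U_{s_p})\ \Longrightarrow\ h_{p+q}(Z).\tag{1}$$

We also need an additivity property. Suppose that $T(Z_1)$ and $T(Z_2)$ are connected and that $h_q(Z_i)=0$ for $q<d$. Then $h_q(Z_1\sqcup Z_2)=0$ for $q<d$, and the inclusions induce
$$h_d(Z_1)\oplus h_d(Z_2)\cong h_d(Z_1\sqcup Z_2).\tag{2}$$
Indeed, the Künneth theorem for the triple $T_1'\times T_2'\subset T_1\times T_2'\subset T_1\times T_2$ gives the vanishing and surjectivity. The two projections give injectivity.

## 4. The Mather–Thurston theorem

Put $D_q(Z)=H_q(Y(Z),X(Z))$.

### 4.1. Boxes

An *$l$-box* in $\mathbb R^{2n}$ is a product of $l$ bounded open intervals and $2n-l$ points, in any order. Fix an $l$-box $Q$ with $l\geq1$, and one of its interval factors. Let $e$ be the corresponding basis vector. Write $Q_J$ for the set obtained by replacing that factor by $J\subset\mathbb R$.

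**Lemma 5.** *If $J$ is a bounded half-open interval, then $X(Q_J)$ and $Y(Q_J)$ are contractible.*

*Proof.* By symmetry, take $J=(a,b]$. Consider a finite subcomplex, and extend its simplices by zero along $Q_{(-\infty,b]}$. For $0\le s\le b-a$, let $\Psi$ replace $x$ by $x-se$, and also $y$ by $y-se$ in the case of $Y$. Treating $s$ as a new base coordinate, we have $\Psi^*\omega=\omega+d(f\,ds)$, where $df=\iota_e\omega$.

The forward translates of the shadows meet $Q_J\times P$ in a compact set $K$. Choose $\chi(x,u)$ equal to 1 near $K$, with support meeting $Q_J\times P$ in a compact set. For each simplex $A$, consider
$$\Psi^*A+\chi f\,ds.\tag{3}$$
Near $K$ this connection is flat, since its associated 2-form is $\Psi^*(\omega+dA)$. Near the other points of $Q_J\times P$ it equals $\chi f\,ds$, which is also flat. It restricts to $A$ at $s=0$ and to $0$ at $s=b-a$. Thus the inclusion of every finite subcomplex is null-homotopic. ∎

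Lemmas 2 and 5 give
$$Y(Q_{(a,s)})\simeq\Omega Y(Q_{\{s\}}),\qquad\text{and hence}\qquad Y(Q)\simeq\Omega^lF_P.\tag{4}$$
They also show that an inclusion of $2n$-boxes induces an equivalence on $Y$. Indeed, moving one face outwards adds a half-open box.

**Proposition 6.** *For every box $Q$, we have $D_*(Q)=0$. In particular, $F_P$ is $2n$-connected.*

*Proof.* We use induction on $l$. The case $l=0$ was noted in §2.3. Assume $D_*(Q_{\{s\}})=0$ for all $s$. Then $Y(Q_{\{s\}})$ is connected, so Proposition 4 applies to both functors with the cuts $C_s=Q_{\{s\}}$.

*Step 1: closed intervals.* Let $a\le a'<b'\le b$, and let $T$ be $X$ or $Y$. Cut both $Q_{[a,b]}$ and $Q_{[a',b']}$ at all $s\in(a',b')$. For the former, a finite intersection of the covering subcomplexes is
$$T(Q_{[a,s_0)})\times T(Q_{(s_0,s_1)})\times\dots\times T(Q_{(s_p,b]}).\tag{5}$$
Restriction to $Q_{[a',b']}$ changes only the two outer factors, which are contractible. Hence $T(Q_{[a,b]})\to T(Q_{[a',b']})$ is a weak equivalence.

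Since simplices are germs with compact support, $T(Q_{\{s\}})=\operatorname{colim}_{\epsilon\to0}T(Q_{[s-\epsilon,s+\epsilon]})$. Thus $T(Q_{[a,b]})\simeq T(Q_{\{s\}})$ for $a<s<b$. It follows that $D_*(Q_{[a,b]})=0$.

*Step 2: connectedness.* By Proposition 4 and Lemma 5, $X(Q_{[a,b]})$ is equivalent to a one-vertex complex that is a union of contractible subcomplexes. It is therefore simply connected, and so is $X(Q_{\{s\}})$.

Then $Y(Q_{\{s\}})$ is simply connected too. For $l=1$ it is equivalent to $X(Q_{\{s\}})$. For $l>1$ it is a connected loop space with $H_1=0$. By (4), $Y(Q_J)$ is connected for every bounded open interval $J$.

*Step 3: open intervals.* Suppose that $D_d(Q_{(c,c')})\ne0$, with $d$ minimal over all bounded open intervals. Choose $a<c<c'<b$. Apply (1) to $Q_{[a,b]}$, with cuts indexed by $S=[c,c']$. The abutment is zero by Step 1.

By (2), (5) and Lemma 5, the rows $q<d$ and the column $p=0$ vanish, and
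$$E^1_{p,d}=\bigoplus_{s_0<\dots<s_p}\ \bigoplus_{i=1}^pD_d(Q_{(s_{i-1},s_i)}).$$
Hence $E^2_{1,d}=E^\infty_{1,d}=0$, so $d^1:E^1_{2,d}\to E^1_{1,d}$ is onto.

Inclusions of intervals define a map $\varepsilon:E^1_{1,d}\to D_d(Q_{(c,c')})$. It is onto, because $c,c'\in S$. For $\xi\in D_d(Q_{(s_0,s_1)})$ and $\xi'\in D_d(Q_{(s_1,s_2)})$, we have
$$d^1(\xi,\xi')=\xi'_{(s_1,s_2)}-(\xi+\xi')_{(s_0,s_2)}+\xi_{(s_0,s_1)}.$$
Thus $\varepsilon d^1=0$. This forces $D_d(Q_{(c,c')})=0$, a contradiction.

The last assertion follows from (4), since $Y(Q)$ is connected for all boxes. ∎

### 4.2. Arbitrary manifolds

**Lemma 7.** *The space $Y(Z)$ is connected for every locally closed $Z\subset M$.*

*Proof.* By Lemma 2, if $Y(C)$ and $Y(Z\setminus C)$ are connected, then so is $Y(Z)$. Since supports are compact, this reduces us to $Z$ in a Darboux chart.

Let $A$ be a vertex. Choose a compact $K\subset Z$ such that $A$ is supported over the interior of $K$ in $Z$, and let $\partial K$ be the frontier of $K$ in $Z$. Take a cubical grid, and let $L$ and $L_0$ be the unions of the closed cubes meeting $K$ and $\partial K$ respectively.

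If the grid is fine, $A$ has a representative defined near $L$ and zero near $L_0$. So $A$ lies in the image of
$$Y(L\setminus L_0)\to Y(K\setminus L_0)\subset Y(Z).$$
The set $L\setminus L_0$ is a finite union of open cells of the grid, and these are boxes. Remove them one at a time in order of increasing dimension. Lemma 2 and Proposition 6 show that $Y(L\setminus L_0)$ is connected. ∎

Thus (1) is available for every system of cuts.

**Lemma 8.** *Let $h_*$ be as in §3. Suppose $h_q(U)=0$ for all $q<d$ and all open $U\subset M$. Then for every open cover $U=\bigcup V_i$, the images of the groups $h_d(V_i)$ generate $h_d(U)$.*

*Proof.* By compactness of supports and induction, it suffices to treat $U=V_1\cup V_2$. Choose a continuous $\mu:U\to[0,1]$ equal to 0 outside $V_2$ and to 1 outside $V_1$. Use the cuts $\mu^{-1}(s)$, $0<s<1$. By (1), the groups $h_d(U_s)$ generate $h_d(U)$. Now $U_s$ is the disjoint union of $\{\mu<s\}\subset V_1$ and $\{\mu>s\}\subset V_2$. Apply (2). ∎

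**Theorem 9.** *For every symplectic manifold $M$, the map $j:X(M)\to Y(M)$ is a homology isomorphism.*

*Proof.* Otherwise, take $d$ minimal such that $D_d(U)\neq0$ for some open $U\subset M$. Cover $U$ by Darboux boxes. Lemma 8 and Proposition 6 give $D_d(U)=0$. ∎

### 4.3. Proof of Theorem C

Take $P$ to be a point. A simplex of $\overline B\mathrm{Symp}_c(M)$ is a closed 2-form $\Omega$ on $\Delta^q\times M$, with $\Omega^{n+1}=0$, which equals $\omega$ on each fibre and outside a compact set. The natural map to $\mathcal L(M)$ is pull-back by $(t,y,x)\mapsto(t,x)$.

Let $\Lambda$ be the contractible simplicial group of compactly supported 1-forms on $\Delta^q\times M$. Let $\mathcal L_0\subset\mathcal L(M)$ consist of the simplices with $z^*\Omega-\omega\in d\Lambda$. This is a union of components, since it is defined by the vanishing of a class in $H^2_c(M;\mathbb R)$. We have maps
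$$\overline B\mathrm{Symp}_c(M)\to\mathcal L_0\to d\Lambda .$$
Homotopy fibres over the connected space $d\Lambda$ are obtained by pulling back the Kan fibration $d:\Lambda\to d\Lambda$.

For $\mathcal L_0$, the homotopy fibre consists of the compactly supported marked structures of type (b). By Lemma 3, it deformation retracts to $Y(M)$. In particular $\mathcal L_0$ is connected.

For $\overline B\mathrm{Symp}_c(M)$, the homotopy fibre $\widetilde X$ consists of those $\beta\in\Lambda$ which are closed on the fibres and satisfy $(\omega+d\beta)^{n+1}=0$. For such $\beta$, the flow $\psi_s$ exists globally and is symplectic on each fibre. Put $\Psi(r,\cdot)=\psi_r$ and
$$\widetilde\beta=\Psi^*\beta+\int_0^r\psi_s^*\iota_{W_s}\omega\,ds .$$
Then $\omega+d\widetilde\beta=\Psi^*(\omega+d\beta)$, so $\widetilde\beta$ is a natural homotopy in $\widetilde X$, starting at $\beta$ and stationary on $X(M)$.

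Since $\beta(W_s)=0$, we have $\frac d{ds}(s\psi_s^*\beta)=\psi_s^*(\beta+s\,\iota_{W_s}d\beta)$. Hence the homotopy ends at $\beta^\sharp$, and $\widetilde X$ deformation retracts to $X(M)$.

The map of homotopy fibres is therefore equivalent to $j$. Theorem 9 and the Serre spectral sequence finish the proof. ∎

## 5. The first nonzero homotopy group

For a 1-simplex $H\,dt$ of $X(M)$, put
$$\operatorname{Cal}(H\,dt)=\int_0^1\!\!\int_MH\,\omega^n\,dt\ \in C_c^\infty(P).$$
Poisson brackets of compactly supported functions have integral zero. So the flatness equation shows that $\operatorname{Cal}$ is a cocycle.

The next proposition is due to Banyaga [B] when $P$ is a point. To include parameters, we use Herman's theorem [He], in the form stated in [HRT, Theorem 3]:

> Let $\mathbb T$ be a torus, with translations $R_\lambda$. There is a minimal (Diophantine) translation $R_\gamma$ such that every diffeomorphism $g$ that is $C^\infty$-close to the identity can be written $g=R_\lambda\varphi R_\gamma\varphi^{-1}R_\gamma^{-1}$. Here $(\lambda,\varphi)$ depends smoothly on $g$, and equals $(0,\mathrm{id})$ for $g=\mathrm{id}$.

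**Proposition 10.** *The map $\operatorname{Cal}:H_1X(\mathbb R^{2n})\to C_c^\infty(P)$ is an isomorphism.*

*Proof.* Surjectivity is clear. Below, $M$ is a product of $2n$ lines and circles $\mathbb R/\ell\mathbb Z$, with the standard symplectic form.

*Step 1: translations act trivially on $H_1X(M)$.* By Lemma 8, it suffices to consider a small translation and a 1-simplex $A$ supported in a small ball. In a chart, formula (3) with a compactly supported cut-off gives a flat connection over a square. Two opposite sides are $A$ and its translate. The other two sides both equal $\chi f\,ds$, and they cancel.

*Step 2: $\operatorname{Cal}$ is injective for the torus $\mathbb T=(\mathbb R/\ell\mathbb Z)^{2n}$.* Splitting off fibrewise means gives $X(\mathbb T)=X^0\times X^c$. Here $X^0$ consists of the flat connections of mean zero, and $X^c$ of the closed $C_c^\infty(P)$-valued 1-forms on simplices. Integration identifies $H_1X^c$ with $C_c^\infty(P)$. It remains to show that $H_1X^0=0$.

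A 1-simplex of $X^0$ is a family $g_{t,u}$ of Hamiltonian isotopies starting at the identity, trivial for $u$ outside a compact set. The square $(s,t)\mapsto g_sg'_t$ shows that $[gg']=[g]+[g']$. After subdividing, we may assume that every $g_{t,u}$ is close to the identity. Herman's theorem then gives smooth families $\lambda_{t,u}$ and $\varphi_{t,u}$.

The map $\varphi R_\gamma\varphi^{-1}$ is symplectic, so $\varphi^*\omega$ is $R_\gamma$-invariant. By minimality it has constant coefficients. Being cohomologous to $\omega$, it equals $\omega$.

Composing $\varphi_{t,u}$ on the right with translations does not change $\varphi R_\gamma\varphi^{-1}$. Choose these translations to cancel the flux, so that $t\mapsto\varphi_{t,u}$ is a Hamiltonian isotopy. Then $t\mapsto R_{\lambda_{t,u}}$ is Hamiltonian too, so $\lambda=0$. By Step 1,
$$[g]=[\varphi]-[R_\gamma\varphi R_\gamma^{-1}]=0.$$

*Step 3: unrolling the torus.* Let $M=M'\times\mathbb R/\ell\mathbb Z$, with cuts $M'\times\{s\}$ for $s\in[0,\ell/2]$. By (1),
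$$H_1X(M)=\operatorname{coker}\Big(\bigoplus_{s<s'}H_1X(U_s\cap U_{s'})\to\bigoplus_sH_1X(U_s)\Big).$$
Lift $U_s$ to $M'\times(s,s+\ell)$. On each of the two pieces of $U_s\cap U_{s'}$, the two lifts agree or differ by a translation. By (2) and Step 1, the lifts induce a homomorphism $H_1X(M)\to H_1X(M'\times\mathbb R)$.

Iterating, we find that $H_1X((0,\ell)^{2n})\to H_1X(\mathbb R^{2n})$ factors through $H_1X(\mathbb T)$. After a translation, any class in $H_1X(\mathbb R^{2n})$ comes from such a box, for $\ell$ large. If its Calabi invariant is zero, it vanishes by Step 2. ∎

**Theorem 11.** *The map $\operatorname{cs}:\pi_{2n+1}F_P\to C_c^\infty(P)$, defined using $\theta=z^*A$, is an isomorphism.*

*Proof.* For a simplex $A$ of $Y(Z)$, let $\theta$ be its pull-back to the diagonal $x=y$, and put
$$\eta=\theta\wedge\sum_{i=0}^n(\omega+d\theta)^i\wedge\omega^{n-i}.$$
This form has compact support on $\Delta^q\times Z$, and $d\eta=(\omega+d\theta)^{n+1}-\omega^{n+1}=0$.

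For an $l$-box $Q$, integrating $\eta$ over $\Delta^{2n+1-l}\times Q$ therefore defines a cocycle $c_Q$ on $Y(Q)$ with values in $C_c^\infty(P)$. The same formula defines a cochain on $Y(Q_{(a,s]})$ which extends $c_{Q_{(a,s)}}$. By Stokes' theorem, its coboundary is the pull-back of $\pm c_{Q_{\{s\}}}$. Hence the evaluations of these cocycles on homotopy groups correspond, up to sign, under (4).

For $l=0$, the evaluation is $\operatorname{cs}$. For $l=2n$ and $A=j(H\,dt)$, we have $\eta=(n+1)H\,dt\wedge\omega^n$. So for a $2n$-box $Q$, the isomorphisms
$$\pi_{2n+1}F_P\cong\pi_1Y(Q)\cong H_1Y(Q)\cong H_1X(Q)\cong H_1X(\mathbb R^{2n})$$
carry $\operatorname{cs}$ to $\pm(n+1)\operatorname{Cal}$. The last isomorphism holds because inclusions of $2n$-boxes induce equivalences on $Y$, hence homology isomorphisms on $X$. Apply Proposition 10. ∎

Taking $P$ to be a point proves Theorem B.

## 6. Realizing formal data

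In Theorem A, condition 1 implies condition 2 because $(z^*\Omega_u)^{n+1}=0$. Assume condition 2. We construct marked structures $(\Omega_u,\theta_u)$ relative to $\sigma_u$, one handle at a time, starting with $\theta_u=0$ near $\partial D^k$.

### 6.1. One handle

Let $H=D^m\times D^l$ be a handle, with coordinates $(v,w)$. The family is already given near
$$\Sigma=(\partial D^m\times D^l\times D^k)\cup(H\times\partial D^k).$$
Near $H\times D^k$, trivialize $(E,\omega_u)$ symplectically and write $\sigma_u=d\lambda_u$. Put $\vartheta_u=\lambda_u+\theta_u$. Then $(\Omega_u,\vartheta_u)$ is a marked structure of type (a). For any such structure, including a concordance, the form $\vartheta\wedge(d\vartheta)^n$ is closed.

*If the germ along $\Sigma$ is concordant to one that extends over $H\times D^k$, then it extends too.* To see this, choose a function $\chi(v,w,u)$ equal to 0 near $\Sigma$ and to 1 outside a small neighbourhood of $\Sigma$. Pull the concordance back to the graph of $\chi$, and glue the result to the given extension.

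By Lemma 3, we may thus assume that the germ is a connection $A$. Choose $c:D^k\to[0,1]$, zero near $\partial D^k$, such that $A_u$ is defined over all of $H$ for $u\in\operatorname{supp}(1-c)$. The base maps
$$(v,w)\mapsto\big((1-s+s\,c(u))v,\ (1-s)w\big)$$
give a concordance along $\Sigma$ from $A$ to a connection $A'$. This connection is independent of $w$ and vanishes for $u$ near $\partial D^k$.

If $m=0$, then $A'=0$. Otherwise, restricting $A'$ to $\partial D^m$ defines a class in $\pi_{m-1}F_P$. If this class vanishes, then radial retraction and (S1) give a concordance along $\Sigma$ from $A'$ to zero, and zero extends. We draw three conclusions.

**(i)** For $m\le2n+1$, an extension exists, by Proposition 6.

**(ii)** For $m=2n+1$, we can change the extension so as to add any prescribed element of $C_c^\infty(P)$, independent of $w$, to
$$u\mapsto\int_{D^m\times\{w\}}\vartheta_u\wedge(d\vartheta_u)^n .$$
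Indeed, instead of extending zero by zero, extend it by a representative of $\xi\in\pi_{2n+1}F_P$ supported in the interior of $D^m$. By Stokes' theorem, the integral is $\operatorname{cs}(\xi)$ plus an integral over the fixed concordance on $\partial D^m\times\{w\}$. Theorem 11 lets us prescribe $\operatorname{cs}(\xi)$.

**(iii)** For $m=2n+2$, Theorem 11 and Stokes' theorem show that an extension exists if the function
$$o(u)=\int_{\partial D^m}\vartheta_u\wedge(d\vartheta_u)^n=\int_{D^m}(\sigma_u+d\bar\theta_u)^{n+1}\tag{6}$$
vanishes. Here $\bar\theta_u$ is any extension of the 1-form $\theta_u$ over the handle.

### 6.2. Existence in Theorem A

We may assume $N$ connected. If $\dim N\le2n+1$, or if $N$ is noncompact, then $N$ is built from handles of index at most $2n+1$. In the noncompact case, use an exhausting Morse function without local maxima. Then (i) suffices.

Let $N$ be closed of dimension $2n+2$. Choose a handle decomposition, ordered by index, with a single top handle $D$. Extend over all other handles by (i). The form $(\sigma_u+d\bar\theta_u)^{n+1}$ vanishes outside $D$. If $N$ is orientable, (6) gives
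$$o(u)=\int_N\sigma_u^{n+1}=0,$$
and we are done.

If $N$ is not orientable, there is a $(2n+1)$-handle $H'=D^{2n+1}\times[-1,1]$ such that $D\cup H'$ is not orientable. The two faces $D^{2n+1}\times\{\pm1\}$ then receive the same orientation from $\partial D$. So changing the extension over $H'$ as in (ii) changes $o$ by $\pm2\operatorname{cs}(\xi)$.

This change does not depend on the primitive of $\sigma_u$ used on a face. Indeed, two primitives differ by an exact form, and the old and new extensions agree near the boundary of the face. Since $o\in C_c^\infty(P)$, we can make $o$ zero and apply (iii). ∎

### 6.3. Proof of Corollary D

Necessity is clear. Conversely, the given 2-form defines an epimorphism $TN\to E$ onto a symplectic bundle of rank $2n$.

The manifold $N$ has the homotopy type of a complex of dimension at most $2n+2$. So the only obstruction to lifting $(E,a)$ to $B\Gamma$ is the primary one, in $H^{2n+2}(N;\pi_{2n+1}F)$. Compute it using the handles of a triangulation. By Theorem B it is represented by the cochain (6), whose integrand vanishes on the lower handles. It therefore equals $a^{n+1}=0$, and the required $\Gamma$-structure exists.

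Now apply Haefliger's theorem [H]: on an open manifold, a $\Gamma$-structure together with an epimorphism from $TN$ onto its normal bundle is homotopic, as a pair, to a $\Gamma$-foliation with its normal projection. The transverse symplectic form of this foliation is the desired form. ∎

## 7. Failure in dimension $2n+3$

Let $N=S^2\times S^{2n+1}$. Map $S^2$ to a line in $\mathbb{CP}^n$ with degree 2, and map $S^{2n+1}$ to $\mathbb{CP}^n$ by the Hopf map. Their Whitehead product is divisible by 2 in $\pi_{2n+2}\mathbb{CP}^n=\mathbb Z/2$, so it vanishes. Up to homotopy, the two maps therefore extend to a smooth map $f:N\to\mathbb{CP}^n$.

Let $f_p$ be $f$ precomposed with a degree $p$ self-map of the factor $S^{2n+1}$. Pulling back $\exp^*\omega_{FS}$ gives a $\Gamma$-structure $\Omega^{(p)}$ on $f_p^*T\mathbb{CP}^n$ with $z^*\Omega^{(p)}=f_p^*\omega_{FS}$. Its class $a\in H^2(N;\mathbb R)$ is nonzero and independent of $p$, and $a^{n+1}=0$.

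These bundles are all isomorphic over $S^2$. The remaining cells of $N$ have dimensions $2n+1$ and $2n+3$, and the odd homotopy groups of $BU(n)$ are finite. Hence there are $p\ne q$ for which the symplectic bundles are isomorphic. Identify them.

Take $k=1$, with boundary values $\Omega^{(p)}$ and $\Omega^{(q)}$. Let $\omega_u$ be constant, and let $\sigma_u$ interpolate between $f_p^*\omega_{FS}$ and $f_q^*\omega_{FS}$ within the class $a$. Condition 2 of Theorem A holds.

Suppose that condition 1 holds too. Put $\rho_u=z^*\Omega_u$. By Hodge theory, $\rho_u=\rho_0+d\theta_u$ with $\theta_u$ smooth in $u$. Let $\zeta_u=\dot\theta_u\wedge\rho_u^n$. Since $\rho_u^{n+1}=0$ for all $u$,
$$d\zeta_u=\frac1{n+1}\frac d{du}\rho_u^{n+1}=0,\qquad\zeta_u\wedge\rho_u=0 .$$
Thus $[\zeta_u]\smile a=0$. Since $a\neq0$, this forces $\int_{S^{2n+1}}\zeta_u=0$.

On $\{*\}\times S^{2n+1}$, write $\rho_0=d\lambda$ and $\vartheta_u=\lambda+\theta_u$. Then
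$$\frac d{du}\int_{S^{2n+1}}\vartheta_u\wedge(d\vartheta_u)^n=(n+1)\int_{S^{2n+1}}\zeta_u=0 .$$
But at the two ends this integral equals $p\kappa$ and $q\kappa$, where $\kappa\ne0$ is the contact volume of the Hopf fibration. This contradiction completes the proof of Theorem A. ∎

The example uses one parameter and a prescribed cohomology class. I do not know whether the case $k=0$ of Theorem A holds for closed manifolds of dimension $2n+3$.
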